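\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\makeatletter\@addtoreset{equation}{section}\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\XX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\pr}{\operatorname{pr}}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
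\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Rational points on smooth sextic double solids over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rational points are potentially dense on every smooth sextic double solid over a global function field of sufficiently large characteristic. The main tool is a Lefschetz theorem for spaces of sections.
\end{abstract}

\maketitle

Throughout, $p$ is a prime larger than a suitable absolute constant, and $\ell\ne p$ is another prime.

\section{Introduction.}

Rational points on a variety over a field $K$ are \emph{potentially dense} if they are Zariski dense over some finite extension of $K$. This is expected of smooth Fano varieties over number fields, and also over global function fields of large characteristic.

For smooth Fano $3$-folds over number fields, the expectation was confirmed in \cite{BT} and \cite{HT} for all families but one. The exception is the family of \emph{sextic double solids}, the double covers $\pi:X\to\PP^3$ ramified along a sextic surface $S$. They are given by an equation
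$$u^2=f(x_0,x_1,x_2,x_3)$$
in $\PP(1,1,1,1,3)$. Cheltsov and Park \cite{CP} proved potential density when $S$ is nodal and has at least one node. They also explained why their argument stops there: a smooth $X$ is birationally super-rigid and is not birational to an elliptic fibration, in characteristic zero and in characteristic greater than $5$. Recently, Cheltsov and Tschinkel \cite{CT} found a family of codimension three of smooth sextic double solids with potentially dense rational points in characteristic zero. Their construction needs a rational or elliptic curve on $S$, and a very general sextic has no such curve.

In this paper we solve the problem over function fields.

\begin{theoremA}
There is a constant $p_0$ such that rational points are potentially dense on every smooth sextic double solid over every global function field of characteristic $p\ge p_0$.
\end{theoremA}

The $3$-fold need not be general or isotrivial, and its bad reductions are arbitrary. If $K=\FF_q(B)$ for a curve $B$, then points over $\overline\FF_q(B)$ are dense by \cite{dJS} and \cite[IV.6]{Ko}. The difficulty is to find sections of unbounded degree over \emph{one} finite field.

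The proof also gives the order of growth predicted by Batyrev and Manin \cite{BM} as a lower bound. A \emph{line} on $X$ is a curve of anticanonical degree one. An \emph{Eckardt point} is a point that lies on infinitely many lines. Such points occur only for the two special types of equation in Lemma~\ref{eckardt}.

\begin{theoremB}
Let $X$ be as in Theorem~A, and suppose that it has no Eckardt points. For every $\epsilon>0$ there is a finite extension $K'$ of the ground field such that
$$\sum_{x\in X^\circ(K')}\mathrm{Ht}(x)^{-1+\epsilon}=\infty$$
for every dense open subset $X^\circ\subset X_{K'}$. Here $\mathrm{Ht}$ is the anticanonical height over $K'$.
\end{theoremB}

Both results come from a Lefschetz theorem. We take a model of $X$ over $B$, and consider its sections of degree $e$ with nearly balanced normal bundle. We enlarge their moduli space by allowing very free rational curves of degree at most $6$ to break off. This gives a smooth variety $N$ with a normal crossing divisor $\Delta$, defined precisely in Section~\ref{s-lef}.

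\begin{theoremC}
There is an absolute constant $\kappa>0$ such that $H^i(N,\Delta;\Ql)=0$ for all $i\le\kappa e$ and all large $e$.
\end{theoremC}

Theorem~C forces cancellation in a weighted count of sections. The weight of a section is an Euler product, and we arrange that all these products have the same sign at one real point. This is incompatible with sections being scarce.

The idea of counting points through the low degree cohomology of moduli spaces, with exponential bounds for the rest, is that of \cite{EVW}. For rational curves, related methods treat hypersurfaces of very large dimension \cite{BrSa} and quartic del Pezzo surfaces \cite{DLTT}. We do not compute the cohomology of the space of sections, or even its number of components. Proposition~\ref{gap} is an analogue in characteristic $p$ of the codimension estimates in \cite{LRT}. Upper bounds for the number of points, obtained from dimension estimates, can be found in \cite{Gl}; see also \cite{Ta}.

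\begin{remark}
We do not prove potential density over number fields, and that problem remains open. Nor do we compute $p_0$.
\end{remark}

\section{Rational curves of small degree.}\label{s-small}

In this section $X$ is a smooth sextic double solid over an algebraically closed field $F$ of characteristic zero or $p$. Degrees are taken with respect to $H=-K_X$. A \emph{conic} is an irreducible rational curve of degree two, possibly singular.

Points and curves are defined over a large algebraically closed field $\Omega\supset F$. We write $\dim(a/b)$ for the transcendence degree of $F(a,b)$ over $F(b)$. A point $x$ is \emph{generic} if $\dim(x)=3$, and a pair is generic if $\dim(x,x')=6$.

A statement about dimensions of constructible sets that parametrize $X$, together with subvarieties and maps of bounded degree, holds for all large $p$ once it holds in characteristic zero. We call such statements \emph{bounded} and prove them in characteristic zero. There $\operatorname{Pic}(X)=\ZZ H$, $H^3=2$, $c_2(X)\cdot H=24$, and all plane sections of $S$ are reduced.

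We use the following facts from \cite[II.3, IV.3]{Ko} for rational curves of bounded degree $d$. A curve through a generic point is free, so $d\ge2$. A curve through a generic pair is very free, so $d\ge4$. Free curves through any given point depend on $d-2$ parameters, and very free curves through two given points on $d-4$.

\begin{definition}
A \emph{tooth} is a very free map $\PP^1\to X$ of degree $4$, $5$ or $6$ that is birational onto its image. It is \emph{generic} if it is a generic point of a component of the space of teeth.
\end{definition}

\begin{lemma}\label{eckardt}
Let $o$ be an Eckardt point with $\pi(o)=(1:0:0:0)$. In suitable coordinates,
\begin{enumerate}
\item $f=f_3^2+f_6(x_1,x_2,x_3)$ if $\pi(o)\notin S$;
\item $f=x_1f_5+f_6(x_2,x_3)$ if $\pi(o)\in S$.
\end{enumerate}
The lines through $o$ sweep out an irreducible surface that determines $o$. The number of Eckardt points is finite and bounded.
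\end{lemma}

\begin{proof}
If $\pi(o)\notin S$, write $f=f_3^2+x_0^2h_4+x_0h_5+h_6$, where the $h_i$ do not involve $x_0$. The directions of lines through $o$ are the common zeros of the $h_i$. Hence the $h_i$ have a common irreducible factor $h$, and $f=f_3^2+hh'$. The form $h'$ is constant, since otherwise $S$ is singular where $f_3=h=h'=0$.

If $\pi(o)\in S$, then $f$ is a square on every line through $\pi(o)$ in the tangent plane. The tangent plane section is reduced, so it consists of six lines through $\pi(o)$.

Thus the surface is a cone with vertex $o$, over a plane sextic or a curve of genus two. It is a component of the locus of lines, which is not all of $X$.
\end{proof}

\begin{lemma}\label{trees}
Let $x,x',y$ lie on a connected curve of degree at most $\beta$ with rational components.
\begin{enumerate}
\item If $y$ is not an Eckardt point, then $\dim(x/y)\le\beta$, and the inequality is strict for generic $x$. If $y$ is an Eckardt point and $x$ is generic, then $\beta\ge3$.
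\item If $(x,x')$ is generic, then $\dim(x,x',y)\le\beta+3$. In the case of equality the curve is the image of a generic tooth of degree $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\beta\le3$. The claim is clear if $x$ is not generic. Otherwise $x$ lies on a free component $C$. If $y\in C$, then $\dim(x/y)\le\deg C-1$. If not, then $\beta=3$ and $C$ is a conic meeting a line through $y$. This gives $\dim(x/y)\le2$ unless $y$ is an Eckardt point.

(2) We may assume that $\beta\le6$, and must bound $\dim(y/x,x')$ by $\beta-3$. A conic through a generic point, or a quartic through a generic pair, contains no Eckardt point by a count of parameters. So it meets only finitely many lines.

Suppose that one component $C$ contains $x$ and $x'$. If $y\in C$, then $\dim(y/x,x')\le\deg C-3$, as required. Let $y\notin C$. For $\beta=5$, the point $y$ lies on one of the finitely many lines meeting the quartic $C$, so $\dim(y/x,x')\le1$. For $\beta=6$, either $y$ is not generic or it lies on a free conic meeting the quartic $C$, so $\dim(y/x,x')\le2$.

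Suppose that no component contains both $x$ and $x'$. Two conics that meet, or that are joined by a line, contain no generic pair. Hence $\beta\ge5$. For $\beta=5$ the curve consists of a conic through $x$, say, and a cubic through $x'$. The curve and $x'$ together have dimension at most $3$ over $x$. So the curve is algebraic over $(x,x')$, and $\dim(y/x,x')\le1$. Finally, let $\beta=6$ and $\dim(x,x',y)=9$. By the preceding paragraph no component contains two of the three points. Then the curve consists of three conics, two of which meet. This is impossible.
\end{proof}

The next lemma is related to the results of \cite{BeSt} on hypersurfaces.

\begin{lemma}\label{genus}
In characteristic zero, let $V\subset X_\Omega$ be a surface containing a generic point. Then the normalization of $V$ has sectional genus at least two.
\end{lemma}

\begin{proof}
Otherwise there is a normal one-parameter family $\VV$ of such normalizations that dominates $X$. The ramification divisor of $\VV\to X$ cuts on a general fiber $V'$ an effective divisor of class $K_{V'}+H$ and of non-positive degree. This divisor is zero. By purity of the ramification locus, $\VV\to X$ is \'etale along $V'$. Thus $V'$ is a smooth del Pezzo surface with trivial normal bundle, and $c_2(X)\cdot V'=c_2(V')\le11$. But the left side is a positive multiple of $24$.
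\end{proof}

\begin{lemma}\label{graphs}
Put $r=32$ and fix distinct points $t_1,\dots,t_r\in\PP^1(F)$. Let $V\subset X_\Omega$ be an irreducible surface that is not a cone of lines. Let $x_1,\dots,x_r$ be independent generic points of $V$ over a field of definition. Suppose that a genus zero stable map to $\PP^1\times V$ of bidegree $(1,\beta)$ passes through all $(t_i,x_i)$. Then $\beta\ge37$. If $V$ contains a generic point of $X$, then $\beta\ge65$.
\end{lemma}

\begin{proof}
Assume that $\beta\le64$, and take dimensions over the field of definition of $V$. The component dominating $\PP^1$ is the graph of a map $y$ of degree $d$. Put $h=\dim(y(t_1),\dots,y(t_r))$. Let $I$ be the set of indices $i$ such that a tree is attached over $t_i$. As in Lemma~\ref{trees}(1),
\begin{equation}\label{e-graph}
2r\le h+\beta-d,
\end{equation}
and in the second case we may subtract $|I|$ from the right side.

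We claim that $h\le d+\frac34r+3$. If no two of the $y(t_i)$ are independent generic points of $V$, this follows from $h\le r+1$ and $h\le4d+3$. Otherwise $H^2\cdot V\le d^2$ by the Hodge index theorem. The statement is then bounded, and we pass to characteristic zero.

The map $y$ lifts to a very free curve on the minimal resolution $\tilde V$ of the normalization. Hence $\tilde V$ is rational and $h\le2-K_{\tilde V}\cdot y$. If $K_{\tilde V}+\frac32H$ is nef, the claim follows from $h\le\frac32d+2$ and $h\le2r$. If not, the cone theorem shows that $\tilde V$ is a $\PP^1$-bundle whose fibers $\mathfrak f$ are lines; the plane is excluded because $H^2$ is even. Surfaces in $|H|$ are normal of sectional genus two, so $H^2\ge4$. Put $a=y\cdot\mathfrak f$. Since $K_{\tilde V}+2H\equiv(H^2-2)\mathfrak f$, we have $h\le2d-2a+2$. Projection to the base gives $h\le r+2a+1$. Adding these proves the claim.

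Now \eqref{e-graph} gives $\beta\ge37$, and $\beta\ge37+|I|$ in the second case. It remains to treat that case when $r'=r-|I|\ge5$. Then $y$ passes through $r'$ independent generic points of $V$, so again we may work in characteristic zero. By Lemma~\ref{genus} the system $|K_{\tilde V}+H|$ contains a pencil. The induced map $\PP^1\to\PP^1$ takes independent generic values at $r'$ fixed points, so its degree is at least $(r'-1)/2$. Hence $h\le d+2-(r'-1)/2$, and $\beta\ge2r+|I|+(r'-5)/2>65$.
\end{proof}

\begin{lemma}\label{conics}
A generic tooth does not lift to the incidence variety of pairs consisting of a conic and a point on it, taken closed in the Chow variety times $X$.
\end{lemma}

\begin{proof}
The statement is bounded. Suppose that a lift exists. We get a smooth projective surface $T$ of conics, its normalized universal family $\rho:\CC\to T$, and a lift $\Gamma\to\CC$ of the tooth. The divisor $H$ is $\rho$-ample. The curve $\Gamma$ is very free on a resolution of $\CC$, so $T$ is rational. It moves in a family of dimension $H\cdot\Gamma$. Therefore it is general in its family and is disjoint from the ramification divisor $R$ of $\CC\to X$.

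The divisor $R$ misses the general fiber of $\rho$. Consider the minimal resolution of the preimage of a general curve in $T$. There $K+H$ is relatively nef and has degree zero on the general fiber, so it is relatively numerically trivial. By Zariski's lemma, $R$ consists of whole fibers outside finitely many points of $T$. Hence $R$ misses the image of $\Sigma=\CC\times_T\Gamma$, and $\CC\to X$ is \'etale along this image by purity.

Thus $\rho$ is a conic bundle with smooth total space there. As $\Gamma$ is general, $\Sigma\to\PP^1$ is a smooth rational surface. Let $\mathfrak f$ be its fiber and $\nu=-K_T\cdot\Gamma-2$. On $\Sigma$ we have $H=-K_\Sigma+\nu\mathfrak f$, and
$$H^2=K_\Sigma^2+4\nu,\qquad 12H^2=c_2(X)\cdot\Sigma=c_2(\Sigma)+2\nu.$$
Noether's formula gives $13H^2=6(\nu+2)$. By Riemann--Roch, the direct image of $\OO_\Sigma(H)$ on $\PP^1$ has degree $H^2-\nu-2<0$.

If our conics map birationally to $\PP^3$, this direct image is generically generated by global sections, a contradiction. Otherwise they are double covers of lines. Their two branch points then sweep out $S$, since $\CC\to X$ is \'etale along a general fiber. The trace to $T$ of any $2$-form on $S$ vanishes. So $K_S$ does not separate the two points, although it is very ample.
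\end{proof}

\begin{lemma}\label{quartics}
Through a general point of $X$, in a general direction, there passes a tooth on which $T_X$ is $\OO(2)\oplus\OO(1)^2$, the first summand being its tangent bundle.
\end{lemma}

\begin{proof}
The Gromov--Witten invariant of quartics through two points is nonzero: it is a positive multiple of the entry $a_{03}=21690374400$ of the counting matrix in \cite{Pr}. By Lemma~\ref{trees}(2), applied with $y$ a general point of the curve, a tooth of degree $4$ exists. It has the stated splitting, so its $1$-jet at a point can be deformed arbitrarily.
\end{proof}

\section{Sections through generic points.}\label{s-generic}

Let $X$ be a smooth sextic double solid over $K=\FF_q(B)$, and put $k=\overline\FF_q$. Until Section~\ref{s-eck} we assume that no Eckardt point lies over $S$.

We first choose a model. After extending $K$, all Eckardt points are rational, $B$ has genus $g\ge1$, and $X$ is the generic fiber of a double cover $\XX\to\PP^3\times B$. The cover is given by a section of $\OO(6)\boxtimes A^2$ that vanishes identically on no fiber. If there are Eckardt points, we twist $A$ by a nontrivial $2$-torsion line bundle. This does not affect Theorem~A. It makes each Eckardt point defined over a connected \'etale double cover $B_2\to B$, and not over $k(B)$.

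Let $\EE\subset\XX$ be the closure of the Eckardt points. Let $B^\circ\subset B$ be a dense open set over which the fibers are smooth and have no Eckardt points other than those of $\EE$. Let $Z_\beta\to\XX$ be the space of teeth of degree $\beta$ in these fibers with one marked point. This map is smooth of relative dimension $\beta-2$.

Choose a dense open set $U\subset\XX$ over $B^\circ$ on which Lemma~\ref{quartics} holds. We require that, over $U$, the geometric components of the fibers of $Z_\beta$ be parametrized by finite \'etale covers $U_\beta\to U$. After extending $\FF_q$, choose a geometrically connected Galois cover $\tilde U\to U$, with group $\Pi$, that splits all $U_\beta$ and $B_2$.

The smooth locus $\XX^{\mathrm{sm}}$ of $\XX\to B$ has complement of codimension at least two. By Bertini's theorem, a general complete intersection curve lies in $\XX^{\mathrm{sm}}$ and has geometrically irreducible preimage in $\tilde U$. We change the base to its normalization. Then:
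\begin{itemize}
\item there is a section $y_0\subset\XX^{\mathrm{sm}}$ that meets $U$, with $y_0^*\tilde U$ geometrically connected;
\item $\EE$ is generically \'etale over $B$ and contains no section, over any field of constants.
\end{itemize}

From now on, $O(1)$ may depend on these data, and the degree $e$ is large in terms of them. \emph{Absolute} constants depend neither on them nor on $p$. We write $\varepsilon=C/\log p$ for a suitable absolute constant $C$, so that $\varepsilon$ is as small as we please.

A \emph{stable section} of degree $e$ is a stable map of genus $g$ to $\XX$, of degree one over $B$ and of $H$-degree $e$. It consists of a section, its \emph{handle}, and of rational trees in fibers. Stable sections form a proper stack $\overline M$.

For a section $y$, let $T_y$ be the dual of $y^*\Omega_{\XX/B}$. This is a bundle of rank three, and $H^0(T_y)$ is the tangent space to the space of sections. Let $\lambda(y)$ be the least degree of a quotient line bundle of $T_y$. Comparison of heights, Riemann--Roch and Serre duality give
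\begin{equation}\label{e-basic}
\begin{gathered}
\deg T_y=\deg y+O(1),\qquad 3\lambda(y)\le\deg y+O(1),\\
H^1(T_y(-D))=0\quad\text{if }\deg D\le\lambda(y)-2g.
\end{gathered}
\end{equation}

Let $y$ be defined over $\Omega$, and let $F\supset k$ be algebraically closed. Choose independent generic points $b_1,b_2,\dots$ of $B$ over $F(y)$, and put $x_i=y(b_i)$. The numbers $\dim(x_i/F,x_1,\dots,x_{i-1},b_i)$ do not increase. Let $n_v$ be the number of them equal to $v$, for $v=1,2,3$, and let $h(n)$ be the sum of the first $n$. Then
$$\dim(y/F)=3n_3+2n_2+n_1\le4\deg y+O(1).$$
By semicontinuity, the values of $y$ at any $n$ distinct points of $B(F)$ have dimension at most $h(n)$ over $F$.

The second part of the next lemma replaces generic smoothness.

\begin{lemma}\label{sard}
\begin{enumerate}
\item There is an absolute constant $C_0$ with the following property. If $y$ is the handle of a stable section of degree $e$, and $y'$ is the handle of a generization, then $\lambda(y')\ge\lambda(y)-C_0(e-\deg y)-O(1)$.
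\item We have $n_3\le\max(0,\lambda(y))+\varepsilon\deg y+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_0$ so that $\OO(1)\otimes H^{C_0}$ is very ample on the variety of rank one quotients of $T_X$. Together with $H$, it embeds this variety in a product of two projective spaces. The dimensions of these spaces and the degrees of the equations are absolutely bounded. Let $\mathcal P$ be the closure over $B$. A quotient of $T_y$ of degree $\lambda$ corresponds to a section $\tilde y$ of $\mathcal P$ of bidegree $(\lambda+C_0\deg y+O(1),\deg y)$. The first degree can only drop on passing to the handle of a limit. This proves (1).

For (2), put $n=n_3$ and take $\lambda=\lambda(y)$. Extend $F$ by $b_1,\dots,b_n$ and by the two line bundles defining $\tilde y$. Then $(x_1,\dots,x_n)$ still has dimension at least $3n-2g$. Sections of $\mathcal P$ with these two line bundles are given by their coordinate vectors. The vectors form an open subset of an affine variety with equations of bounded degree. By B\'ezout's theorem, a reduced component $Y$ containing $\tilde y$ has degree at most $C^{\deg y+O(1)}$, with $C$ absolute.

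The affine coordinates of the points $\pi(x_i)$ are ratios of linear functions on $Y$. Choose $3n-2g$ algebraically independent ones, and complete them to a transcendence basis by linear functions. The function field of $Y$ has degree at most $\deg Y$ over the field they generate. A finite extension whose module of differentials has rank $r$ has degree at least $p^r$. Hence, at the generic member $y'$ of $Y$, evaluation at the $b_i$ has differential of rank at least $3n-\varepsilon\deg y-O(1)$.

This differential factors through $H^0(T_{y'})\to\bigoplus T_{y'}|_{b_i}$. Since $T_{y'}$ has a quotient of degree $\lambda+O(1)$, the rank is at most $2n+\max(0,\lambda)+O(1)$.
\end{proof}

\begin{lemma}\label{break}
\begin{enumerate}
\item There is a stable section through $x_1,\dots,x_{n_3}$ of degree at most $\deg y-\frac{37}{32}n_2+O(1)$. If $n_3>0$, we may replace $37$ by $65$.
\item If $n_1\ge2$, then $y$ lies on a geometrically rational curve $V$ in the generic fiber, defined over $\Omega(B)$. There is a stable section through $x_1,\dots,x_{n_3+n_2}$ of degree at most $\deg y-\lfloor n_1/2\rfloor\deg V$.
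\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume that $n_2>0$. Let $\VV\subset\XX$ be the locus of $x_{n_3+1}$ over the algebraic closure of $F(x_1,\dots,x_{n_3})$. Its generic fiber over $B$ has dense rational points, so it is a geometrically integral surface. It is not a cone of lines, because the vertex would give a section in $\EE$. The next $n_2$ points $x_i$ are independent generic points of $\VV$. By properness, \emph{any} $n_2$ points of $\VV$ lie on a stable section in $\VV$ of degree $\deg y$ through $x_1,\dots,x_{n_3}$.

Take $\lfloor n_2/32\rfloor$ generic places $c$, each with a local parameter $t$. Over $\Omega[[\rho]]$, choose $32$ points of $\VV$ above $t=t_i\rho$ that reduce to independent generic points of $\VV_c$. Blow up the points $(c,0)$ of $B\times\operatorname{Spec}\Omega[[\rho]]$, and take the limit of a stable section through all the chosen points. Over each exceptional curve we get a map as in Lemma~\ref{graphs}. Deleting these maps proves (1).

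(2) Fix $x_1,\dots,x_{n_3+n_2}$ instead, so that $\VV$ is a family of curves. Choose two distinct points in each of $\lfloor n_1/2\rfloor$ generic fibers. A stable section in $\VV$ through them contains these fibers, and we delete the corresponding trees.
\end{proof}

\begin{proposition}\label{generic}
There is an absolute constant $0<\eta<1/100$ with the following property. Let $C$ be a stable section of degree $e$, with handle $y$, through $n\ge(\frac13-\eta)e$ independent generic points of $\XX$ over $k$.
\begin{enumerate}
\item We have $3n\le e+O(1)$ and $\lambda(y)\ge4n-e-\varepsilon e-O(1)$.
\item Over each of at most $e/10$ further places of $B^\circ$, mark on $C$ one point or a pair of points. Let $F$ be the algebraic closure of the field generated over $k$ by all the places. Suppose that each of the first $n$ points, and each pair, is generic in its fiber over $F$. Then all the points together have dimension at most $e-s_0+O(1)$ over $F$, where $s_0$ is the number of pairs whose tree is not a generic tooth.
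\end{enumerate}
\end{proposition}

\begin{proof}
(1) Work over the algebraic closure $F$ of the field generated by the $n$ places. Put $d=\deg y$ and $w=e-3n$. Let $I$ be the set of those places that carry a tree, and $D_0\subset I$ the set where $y$ meets $\EE$. Let $h$ be the dimension of the values of $y$ at the $n$ places. Lemma~\ref{trees}(1) gives $3n\le h+e-d-|I|+|D_0|$, that is,
\begin{equation}\label{e-I}
|I|\le w+h+|D_0|-d.
\end{equation}
We also have $n-|I|\le n_3$ and $h+|D_0|\le n+n_2+2n_3$. So $d-n_2\le w+3n_3$. As $n_2\le\frac{32}{37}d+O(1)$ by Lemma~\ref{break}, it follows that $d\le8(w+3n_3)+O(1)$.

Next, $h\le4d+O(1)$. Since $y\not\subset\EE$, we also have $|D_0|\le Cd+O(1)$ with $C$ absolute. Using \eqref{e-I} again, we get $n\le C'(\max(w,0)+n_3)+O(1)$ with $C'$ absolute. For small $\eta$, therefore, $n_3/e$ is bounded below by a positive absolute constant. By Lemma~\ref{sard} the same holds for $\lambda(y)/e$. In particular, $h^0(T_y)=d+O(1)$.

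Now $h\le\dim(y/F)\le h^0(T_y(-D_0))$, and the last number is positive. A nonzero section of $T_y(-D_0)$ spans a line subbundle of $T_y$ of degree at least $|D_0|$. Thus $D_0$ imposes at least $|D_0|-g$ conditions on $H^0(T_y)$, and $h+|D_0|\le d+O(1)$. By \eqref{e-I}, $|I|\le w+O(1)$. This gives $w\ge-O(1)$ and $n_3\ge n-w-O(1)$, and Lemma~\ref{sard} completes the proof.

(2) Let $D$ consist of $D_0$ and the further places. By (1) and \eqref{e-basic},
$$\dim(y/F)\le d-\sum_{c\in D}\bigl(3-\dim(y(c)/F)\bigr)+O(1).$$
Add the dimensions of the marked points over $y$. A single point over a place with a tree of degree $\beta\ge0$ contributes at most $\beta$ by Lemma~\ref{trees}(1), unless $y(c)\in\EE$. In that case it contributes at most $3$, which is cancelled by the displayed sum. For a pair, use Lemma~\ref{trees}(2).
\end{proof}

\section{Unbalanced sections.}

In this section we show that a small loss of balance costs a proportional number of parameters. Put $\theta_0=\eta/40$.

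\begin{proposition}\label{gap}
Let $3\varepsilon<\theta<\theta_0$. For large $e$, the sections $y$ of degree $e$ with
$$(\tfrac13-\theta_0)e\le\lambda(y)\le(\tfrac13-\theta)e$$
form a set of dimension less than $(1-\theta/300)e$.
\end{proposition}

\begin{proof}
Put $c=\theta/300$, and suppose that such a section has $\dim(y/k)\ge(1-c)e$. We use the numbers $n_v$ for $F=k$. For $n=\lambda(y)-2g$, \eqref{e-basic} gives $h(n)\ge3n-ce-O(1)$. As $h(n)\le2n+n_3$, we get
$$n_3\ge(\tfrac13-2\theta_0)e.$$
On the other hand, Lemma~\ref{sard} bounds $n_3$ from above, and gives $2n_2+n_1\ge\theta e$.

Apply Proposition~\ref{generic} to the stable section of Lemma~\ref{break}(1). We obtain
$$3n_3+\tfrac{65}{32}n_2\le e+O(1)\le3n_3+2n_2+n_1+ce+O(1).$$
Thus $n_2\le32(n_1+ce)+O(1)$, and therefore $n_1>3ce$. Now apply Proposition~\ref{generic}(2) to the stable section of Lemma~\ref{break}(2). It gives
$$\lfloor n_1/2\rfloor\deg V\le n_1+ce+O(1).$$
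So $\deg V\le2$. Since $V$ contains a generic point, it is a conic. Hence $y$ lifts to the relative incidence variety of conics over $B$.

The points $x_1,\dots,x_{n_3}$ are independent and generic. Specialize them so that $s=\lceil\eta e/4\rceil$ pairs fall into common fibers, the configuration being otherwise generic. Extend the specialization to the lift of $y$, as a stable map. By Proposition~\ref{generic}(2), at most $e-3n_3+O(1)<s$ pairs fail to lie on generic teeth of the limit. So a generic tooth lifts to the incidence variety, contrary to Lemma~\ref{conics}.
\end{proof}

\section{A Lefschetz theorem.}\label{s-lef}

The aim of this section is Theorem~C.

Let $l$ be the number of conjugacy classes of $\Pi$. Fix points $a_1,\dots,a_l\in U(k)$ in distinct fibers, and a dense open set $B^*\subset B^\circ$ that avoids these fibers. All estimates below are uniform in these choices.

\begin{definition}
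A \emph{comb} is a stable section in $\XX^{\mathrm{sm}}$ through $a_1,\dots,a_l$, each of whose trees is a single tooth lying over $B^*$. We let $N$ be the space of combs of degree $e$ whose handle satisfies $\lambda(y)\ge(\frac13-\theta_0)e$.
\end{definition}

The condition on $\lambda$ is open among combs. Indeed, it says that $H^1$ of the relative tangent bundle vanishes after twisting by every line bundle of a certain degree on $B$, and free teeth do not change this group. By \eqref{e-basic}, $N$ is smooth of dimension $m=e+m_0$, with $m_0$ constant. The reducible combs form a normal crossing divisor $\Delta$, whose branches correspond to the teeth.

Let $j:N\setminus\Delta\to N$ and $\iota:N\to\overline M$ be the inclusions. Put $\GG=R\iota_*j_!\Ql$, so that $H^i(N,\Delta;\Ql)=H^i(\overline M,\GG)$. Put $\theta_1=\theta_0/(6C_0+2)$.

\begin{lemma}\label{product}
Let $C$ be a stable section of degree $e$ whose handle satisfies $\lambda(y)\ge(\frac13-\theta_1)e$. Suppose that one of its trees is a tooth over $B^*$. Then the stalk of $\GG$ at $C$ is zero.
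\end{lemma}

\begin{proof}
The other trees are arbitrary, so $\overline M$ may be very singular at $C$. We show that smoothing the given tooth is nevertheless a product direction. The method is Newton's, as in Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dr}.

We have $e-\deg y\le3\theta_1e+O(1)$. By Lemma~\ref{sard}(1), the inequality defining $N$ holds for all generizations of $C$. Add marked points to make all components of the trees stable; this is a smooth base change. Let $\DD$ be the spectrum of the resulting complete local ring. Let $\tau$ be the smoothing parameter of the node of the given tooth.

Let $\Sigma\subset B$ consist of the places of the other trees, the places of the $a_i$, and the places with singular fiber. Take $b\in\Sigma$, with local parameter $t$, and let $d_b\ge0$ be the degree of its tree. Choose the coordinate $x_0$ general. In the chart $x_0=1$, write $\XX$ as $\Phi(\xi_1,\dots,\xi_4)=0$. Number the coordinates so that $\partial_4\Phi$ has the least order $o_b$ along $y$ at $b$ among the four partial derivatives. Then $\sum o_b=O(1)$.

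Consider a deformation $\phi:C_A\to\XX$ over an Artin ring $A$, and put $\OO=\OO_{B_A,b}$. Near the fiber over $b$, the divisor $x_0=0$ on $C_A$ is finite and flat of rank $d_b$ over $A$. Let $\chi\in A[t]$ be the characteristic polynomial of $t$ on it. Then $x_0$ divides $\chi$ on $C_A$. So $\chi^5$ times any derivative of $\Phi$ of positive order is regular near the fiber, and hence belongs to $\OO$. Put $\delta=\chi^5\partial_4\Phi$, and
$$w_i=t\chi^5\delta^2v_i\quad(i\le3),\qquad w_4=t\chi^5\delta v_4,\qquad v_i\in\mathfrak m_A\OO.$$
Taylor's formula gives
$$\Phi(\xi+w)=t\delta^2\bigl(v_4+\alpha_1v_1+\alpha_2v_2+\alpha_3v_3+\Theta(v)\bigr),$$
where $\alpha_i\in\OO$ and $\Theta\in\OO[v]$ has no terms of degree below two. Thus $v_1,v_2,v_3$ may be chosen freely, and there is a unique $v_4$ for which the bracket vanishes. After homogenizing, $\xi+w$ is a map from the same curve to $\XX$ near the fiber. It has the same $\chi$, and the same $\delta$ up to a unit.

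Call two deformations \emph{close} if, near each $b\in\Sigma$, their marked curves agree and their maps differ in this way. This is a symmetric relation, represented by a closed subscheme $\RR$ of the completed product $\DD\times\DD$. We claim that
\begin{equation}\label{e-smooth}
(\pr_1,\tau\circ\pr_2):\RR\to\DD\times\hat\Aff^1
\end{equation}
is formally smooth. Across a small extension, the second curve can be lifted with the prescribed shape near $\Sigma$ and the prescribed $\tau$. Local lifts of the second map exist. They form a torsor under a sheaf on the union of the handle and the tooth. This sheaf is the relative tangent bundle away from $\Sigma$, and on the handle it contains
$$T_y\Bigl(-\sum_{b\in\Sigma}(1+15d_b+2o_b)\,b\Bigr).$$
The divisor here has degree at most $48\theta_1e+O(1)$. By \eqref{e-basic} and the freeness of the tooth, the sheaf has no $H^1$. This proves the claim.

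Put $\DD_0=\{\tau=0\}$ and $\RR_0=\pr_1^{-1}(\DD_0)$. By \eqref{e-smooth} and symmetry, the maps $\pr_2:\RR_0\to\DD$ and $\RR_0\to\DD_0\times\hat\Aff^1$ are both formally smooth.

Close maps agree over the zeros of $t\chi\delta$. These zeros include the places of the $a_i$, of all trees near $\Sigma$, and of all points mapped outside $\XX^{\mathrm{sm}}$. Hence, at any point of $\RR_0$, the second map is a comb exactly when the first is. It is an irreducible comb exactly when the first is a comb with one tooth and $\tau\circ\pr_2\ne0$.

By regular base change and the K\"unneth formula, $\pr_2^*\GG$ is therefore the pullback of an exterior product on $\DD_0\times\Aff^1$. The second factor is the extension by zero of $\Ql$ from $\Aff^1\setminus\{0\}$. Its stalk at the origin is zero.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Put $\sigma=\theta_1/20$, $\theta=\sigma/1000$, $c=\theta/1000$ and $\kappa=c/2$. Put $\nu=\lfloor(\frac13-2\theta)e\rfloor$ and $s=\lfloor\sigma e\rfloor$. We work over $\Omega$, and take $i\le\kappa e$.

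Let $W\subset N\times B^\nu$ be the open set where the comb has at most $ce$ teeth, its handle has $\lambda\ge(\frac13-\theta)e$, and at least $\nu-ce$ of the $\nu$ places are distinct. Its complement has codimension at least $ce$, by Proposition~\ref{gap} applied with $\theta/2$. Since $j_!\Ql[m]$ is perverse, $H^i(N,j_!\Ql)$ injects into $H^i(W,j_!\Ql)$.

Let $\overline\UU\to\overline M$ be the $\nu$-th fiber power of the universal curve, and $\UU$ the preimage of $W$ in it. Let $\mathcal F$ be the pullback of $j_!\Ql$ to $\UU$. The map $\UU\to W$ is proper, and is an isomorphism away from $\Delta$. So $H^i(\UU,\mathcal F)=H^i(W,j_!\Ql)$, and $\mathcal F[m+\nu]$ is perverse.

Put $P=\PP^3\times B$, and consider the evaluation map $\mathrm{ev}:\UU\to P^\nu$. In one of its fibers, the handle is prescribed, up to finitely many choices, at $\nu-2ce$ or more distinct places. Each tooth has at most five parameters. By \eqref{e-basic}, the fibers have dimension at most
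$$e-3\nu+11ce+O(1)\le7\theta e.$$
As $m\ge3\nu$, the complex $\mathcal K=R\,\mathrm{ev}_*\mathcal F$ lies in perverse degrees at least $\dim P^\nu-7\theta e$. Its restriction to a smooth affine subvariety $Y$ lies in perverse degrees at least $\dim Y-7\theta e$. By Artin's vanishing theorem,
\begin{equation}\label{e-artin}
H^a_c(Y,\mathcal K)=0\quad\text{for }a<\dim Y-7\theta e
\end{equation}
(see \cite[4.1, 4.2.4]{BBD}).

Choose a point $z\in P^\nu$ such that $s$ disjoint pairs of its coordinates lie in common fibers over $B$, and which is otherwise generic over $k$. Stratify each factor $P$ by smooth affine varieties, so that the only stratum of dimension zero is the corresponding coordinate of $z$. Let $\Lambda\subset P^\nu$ be the closed set of points that differ from $z$ in at most $8\theta e$ coordinates. The product strata outside $\Lambda$ have dimension greater than $8\theta e$. By \eqref{e-artin}, the composite
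\begin{equation}\label{e-inj}
H^i(\overline M,\GG)\to H^i(P^\nu,\mathcal K)\to H^i(\Lambda,\mathcal K)
\end{equation}
is injective.

Now take a point of $\overline\UU$ above $\Lambda$. Its stable section passes through $n$ generic points and $s'$ generic pairs, all independent, where
$$n\ge(\tfrac13-3\sigma)e,\qquad s'\ge s-8\theta e,\qquad 3n+6s'\ge e-55\theta e.$$
By Proposition~\ref{generic}, its handle has $\lambda\ge(\frac13-\theta_1)e$, and at most $55\theta e+O(1)<s'$ of the pairs fail to lie on teeth. So Lemma~\ref{product} applies, and the pullback of $\GG$ vanishes on the whole preimage of $\Lambda$ in $\overline\UU$.

By proper base change \cite{Ol}, the map \eqref{e-inj} factors through the cohomology of this preimage. It is therefore zero. Being also injective, it has zero source.
\end{proof}

\section{Counting combs.}

In this section we turn Theorem~C into a numerical estimate.

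Let the points $a_i$ be defined over a finite extension $\FF_Q$ of $\FF_q$. Fix once and for all a finite separable map $B\to\PP^1$. For $B^*$ we take the largest allowed open set that is the preimage of a subset of $\Aff^1$ over which this map is \'etale.

An irreducible comb $y$ is \emph{admissible} if its degree exceeds a fixed large constant and $T_y$ has no subbundle $E$ with
\begin{equation}\label{e-destab}
\deg E>\tfrac13\operatorname{rank}E\cdot\deg T_y+\tfrac12\theta_0\deg y.
\end{equation}
Admissible sections satisfy $\lambda(y)\ge(\frac13-\frac12\theta_0)\deg y-O(1)$. Conversely, an irreducible comb of large degree with $\lambda(y)\ge(\frac13-\frac16\theta_0)\deg y$ is admissible.

For a comb $C$ over a finite field, put $\omega(C)=\prod(1-q_v)$. The product is over the closed points $v$ that carry a tooth, and $q_v$ is the order of the residue field $\FF_v$. Let $\Psi_e(n)$ be the sum of $\omega(C)$ over all combs of degree $e$ over $\FF_{Q^n}$ with admissible handle.

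\begin{lemma}\label{weights}
There is an absolute constant $\kappa'>0$ such that, for each large $e$, we have $\Psi_e(n)=O(Q^{n(m-\kappa'e)})$ as $n\to\infty$.
\end{lemma}

\begin{proof}
On a space of combs with $r$ teeth, let $L$ be the permutation local system of the teeth. Put $L_a=(\bigwedge^aL)(-a)$. Then $\omega$ is the trace function of $\sum(-1)^aL_a$. On the strata of $N$ we have $L_a=R^aj_*\Ql$.

Let $Y$ be a constructible set of handles of degree $d$, and let $Y_r$ be the space of combs of degree $e$ with $r$ teeth and handle in $Y$. We claim that
\begin{equation}\label{e-weight}
H^*_c(Y_r,L_a)\text{ has weights at most }2(\dim Y+e-d)-r/2+O(1).
\end{equation}
Fix a handle $y$, and put $Z=\bigsqcup y^*Z_\beta$ over $B^*$. It is smooth over $B^*$, and its number of components is at most a constant $r_0$. Let $Z^{[r]}\subset Z^r$ be the set of tuples with distinct images in $B$. Use the Leray spectral sequence of this inclusion, whose terms are indexed by partitions of $\{1,\dots,r\}$ (see \cite{To}). In each K\"unneth summand of total degree $i$, at least $r-2i$ indices are singletons carrying a factor $H^0(Z)$. Hence the sign character of $S_a\subset S_r$ does not occur in $H^i(Z^{[r]})$ if $a-2i>r_0$.

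The fiber of $Y_r\to Y$ is a union of components of $Z^{[r]}/S_r$, and has dimension $e-d-r$. By duality, $H^b_c(Y_r,L_a)$ vanishes for $b>2(\dim Y+e-d-r)-(a-r_0)/2$. Its weights are at most $b+2a$ by \cite{De}. As $a\le r$, the claim follows.

Put $c'=\min(\kappa/2,\theta_0/100)$. By \eqref{e-weight}, combs with more than $c'e$ teeth contribute only weights at most $2m-c'e/2+O(1)$, both in $N$ and in $\Psi_e$. Among combs with at most $c'e$ teeth, those with admissible handle lie in $N$. The other handles that occur in $N$ have dimension at most $(1-\theta_0/1800)d$ by Proposition~\ref{gap}, so \eqref{e-weight} disposes of them too.

By the trace formula, it remains to bound the weights of $H^i_c(N,Rj_*\Ql)$. By Theorem~C and duality, this group vanishes for $i\ge2m-\kappa e$. For smaller $i$, strata with $r\le c'e$ contribute weights at most $i+r\le2m-\kappa e/2$. The other strata were treated above.
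\end{proof}

\begin{lemma}\label{complexity}
There is a constant $C_1$, independent of $e$, $Q$ and the $a_i$, such that $\Psi_e(n)$ is a sum of at most $C_1^e$ terms of the form $\pm\alpha^n$.
\end{lemma}

\begin{proof}
We use the following theorem (\cite{Bo}; see also \cite{Ka}). The exponential sums over $\FF_{Q^n}$ of a polynomial of degree $\delta$ in $r$ variables form a sum of at most $C(\delta)^r$ terms $\pm\alpha^n$. Equations of bounded degree can be imposed at the cost of one variable each. So it suffices to express $\Psi_e$ through polynomially many sums with $O(e)$ variables and $O(e)$ equations of bounded degree.

\emph{Admissibility.} Let $N_1$ and $N_2$ be the numbers of rational subbundles of ranks one and two satisfying \eqref{e-destab}. Each of the former lies in each of the latter, by comparison of degrees. Two of the former span one of the latter, and two of the latter meet in one of the former. So if either number is nonzero, one of them equals $1$. The same holds over $k$, and a unique subbundle is rational. Hence the indicator function of admissibility is $(1-N_1)(1-N_2)$.

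We must therefore count sections of four fixed quasi-projective $B$-schemes: $\XX^{\mathrm{sm}}$, the two Grassmann bundles of its relative tangent bundle, and their fiber product. The sections have prescribed degrees of size $O(e)$.

\emph{Reduction to $\PP^1$.} By Weil restriction these become sections $y$ of fixed quasi-projective schemes $\mathcal Y\to\PP^1$. The degrees are recorded by embedding $\mathcal Y$ in a product of projective spaces. Exterior powers of permutation representations are integral combinations of permutation representations. So the sum of $\omega$ over the teeth attached to $y$ is a coefficient of a product
$$\prod_v\Bigl(1+\sum_\gamma\epsilon_\gamma\,|W_{\gamma,y(v)}(\FF_v)|\,z^{\beta_\gamma\deg v}\Bigr).$$
Here $v$ runs over the places of an open subset of $\Aff^1$ with bounded complement, $\epsilon_\gamma=\pm1$, $\beta_\gamma>0$, and the $W_\gamma\to\mathcal Y$ are finitely many fixed affine schemes. Expanding, we sum over monic polynomials $D_\gamma$ with squarefree product $D$, and over points of $W_\gamma$ modulo $D_\gamma$ above $y$. There is a M\"obius factor $\mu(D_\gamma)$ whenever $\epsilon_\gamma=-1$.

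\emph{Equations.} Fix all the degrees; there are polynomially many choices. The variables are the coefficients of $y$, normalized at infinity, of the $D_\gamma$, and of the residues. A congruence becomes an equation once its quotient is added as a variable.

The open conditions say that certain forms in $y$ have no common zero, and that $D$ is prime to its derivative and to the excluded places. We express them by B\'ezout identities with coefficients of degree $O(e)$. When solvable, these identities have an affine space of solutions of constant dimension. The points $a_i$ add boundedly many equations.

Finally, for squarefree $D$ and a nontrivial additive character $\psi$, the Hasse--Davenport relation gives
$$\sum_{w\bmod D}\psi(\operatorname{Tr}w^2)=\mu(D)(-\mathfrak g)^{n\deg D},$$
where $\mathfrak g$ is the quadratic Gauss sum of $\FF_Q$. The trace is the coefficient of $t^{\deg D-1}$ in the remainder of $w^2D'$ modulo $D$. So the signs also have the required form.
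\end{proof}

\begin{corollary}\label{estimate}
There is $e_0$ such that $|\Psi_e(1)|\le C_1^eQ^{m-\kappa'e}$ for $e\ge e_0$. For $e<e_0$ we have $\Psi_e(1)=O(Q^m)$. Both estimates are uniform in $Q$ and the $a_i$.
\end{corollary}

\begin{proof}
After cancellation, every $\alpha$ in Lemma~\ref{complexity} has $|\alpha|\le Q^{m-\kappa'e}$ by Lemma~\ref{weights}. For bounded $e$ there are $O(Q^{m-r})$ combs with $r$ teeth and admissible handle, and each has $|\omega|\le Q^r$.
\end{proof}

\section{Potential density.}

We now prove Theorem~B, and Theorem~A under the assumption of Section~\ref{s-generic}.

\begin{lemma}\label{seed}
There are sections $y_1\subset\XX^{\mathrm{sm}}$ over $k$, of arbitrarily large degree, such that $\lambda(y_1)\ge\frac13\deg y_1-O(1)$ and $y_1^*\tilde U$ is connected.
\end{lemma}

\begin{proof}
Attach to $y_0$ many teeth as in Lemma~\ref{quartics}, with general tangent directions. By \cite[II.7.9]{Ko} we can smooth the curve after discarding boundedly many teeth. Let $s$ teeth remain, and let $y_1$ be a general smoothing. Its degree is $4s+O(1)$. The cover $y_1^*\tilde U$ is connected because $y_0^*\tilde U$ is.

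Specialize a quotient line bundle of least degree, regarded as a curve in the projectivized tangent bundle. On the handle the limit gives a quotient of $T_{y_0}$, of some degree $d$. Such quotients depend on at most $3d+O(1)$ parameters, so this one kills at most $3d+O(1)$ of the general directions. The part of the limit over a tooth has degree at least one. It has degree at least two unless the direction of the tooth is killed. Hence
$$\lambda(y_1)\ge d+2s-\min(s,3d)-O(1)\ge\tfrac43s-O(1).\qedhere$$
\end{proof}

For an admissible section $y$ over $\FF_Q$, put
$$P_y(z)=\prod_{v\in B^*}\Bigl(1+(1-q_v)\sum_{\beta=4}^6|Z_{\beta,y(v)}(\FF_v)|\,(z/Q)^{\beta\deg v}\Bigr).$$
By definition we have an identity of formal power series
\begin{equation}\label{e-series}
\Xi(z):=\sum_e\Psi_e(1)(z/Q)^e=\sum_y(z/Q)^{\deg y}P_y(z).
\end{equation}

\begin{lemma}\label{sign}
Suppose that $Q$ is large and that the Frobenius elements of the $a_i$ represent all conjugacy classes of $\Pi$. Then $P_y$ is holomorphic for $|z|\le5/2$, and $|P_y(z)|=O((6/5)^{\deg y})$ there. Moreover, $|P_y(2)|\ge(3/4)^{\deg y}$, and the sign of $P_y(2)$ does not depend on $y$.
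\end{lemma}

\begin{proof}
Up to a series of size $O(Q^{-1/2})$ on the disc, $\log P_y(z)$ equals
$$-\sum_\beta\sum_{n\ge1}\frac{z^{\beta n}}{n}\cdot\frac{|y^*Z_\beta(\FF_{Q^n})|}{Q^{(\beta-1)n}}.$$
The section $y$ meets $U$, so it leaves $U$ at $O(\deg y)$ points, and the curves $y^*U_\beta$ have genus $O(\deg y)$. Apply the Lang--Weil estimate to the fibers of $Z_\beta$, and Weil's estimate to these curves. The last fraction is then the number of geometric components of $y^*U_\beta$ defined over $\FF_{Q^n}$, up to an error $O(Q^{-n/2}\deg y)$. Hence
$$P_y(z)=\prod_i(1-z^{d_i})\cdot\exp\rho_y(z),\qquad\rho_y(z)=O(Q^{-1/2}\deg y).$$
The series $\rho_y$ has real coefficients, and the $d_i$ are bounded positive integers. There is one factor for each $\FF_Q$-irreducible component of each $y^*U_\beta$.

The arithmetic monodromy group of $y^*\tilde U$ meets every conjugacy class of $\Pi$, so it equals $\Pi$. The number of factors is therefore the number of components of $\bigsqcup U_\beta$, whatever $y$ is.
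\end{proof}

By Corollary~\ref{estimate}, there is a constant $C_2$ such that
\begin{equation}\label{e-upper}
|\Xi(2)|\le C_2Q^{m_0}
\end{equation}
for all large $Q$ and all choices of the $a_i$. Take $y_1$ as in Lemma~\ref{seed}, of degree $e_1$ so large that $(3/2)^{e_1}>2C_2$ and that $y_1$ meets the numerical conditions for admissibility.

Now take $Q$ large, with $y_1$ defined over $\FF_Q$. By Chebotarev's theorem we can choose $\FF_Q$-points $a_i$ on $y_1$ as in Lemma~\ref{sign}. The admissible sections of degree $e_1$ form a smooth variety with the rational point $y_1$. As the $a_i$ vary, these varieties form a bounded family. By the Lang--Weil estimate, ours has at least $\frac12Q^{e_1+m_0}$ rational points.

We claim that
\begin{equation}\label{e-diverge}
\sum_{y\text{ admissible}}(3/Q)^{\deg y}=\infty.
\end{equation}
Otherwise the right side of \eqref{e-series} converges uniformly for $|z|\le5/2$, by Lemma~\ref{sign}. Its terms at $z=2$ all have the same sign. So
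$$|\Xi(2)|\ge\sum_y\Bigl(\frac3{2Q}\Bigr)^{\deg y}\ge\tfrac12(3/2)^{e_1}Q^{m_0},$$
which contradicts \eqref{e-upper}.

Finally, let $Y$ be a surface in $X$ over $\FF_Q(B)$. We count the admissible sections of large degree $e$ that lie in $Y$. Choose a place $v$ of degree $\lfloor e/4\rfloor$. There are $O_Y(q_v^2)$ possible values $y(v)$. By \eqref{e-basic}, the admissible sections with a given value form a variety of dimension $m-3\deg v$. Fix the line bundle $y^*H$ and apply B\'ezout's theorem. It shows that this variety has at most $C_3^eQ^{m-3\deg v+O(1)}$ rational points, with $C_3$ independent of $Q$ and $Y$.

The total is $O_{Y,Q}(C_3^eQ^{3e/4})$. If $Q>(3C_3)^4$, the sections in $Y$ thus make a finite contribution to \eqref{e-diverge}, and the series still diverges on the complement of $Y$.

Therefore $X(\FF_Q(B))$ is Zariski dense. If $X$ has no Eckardt points, no twist was made in Section~\ref{s-generic}. Since $\mathrm{Ht}(y)=Q^{\deg y}$, Theorem~B follows on taking $Q^\epsilon\ge3$.

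\section{Eckardt points on the ramification surface.}\label{s-eck}

It remains to prove Theorem~A when $f=x_1f_5+f_6(x_2,x_3)$. Here $S$ contains six distinct lines through $o=(1:0:0:0)$. We use the tangent line construction of \cite{CT}. Their criterion for a section to have infinite order need not hold, so we give a different argument for this.

Let $L=\{x_1=x_3=0\}$ be one of the six lines, and write $f_6=x_3g_5$. We may assume that $f_5(o)=g_5(1,0)=1$. The plane $x_1=\tau x_3$ cuts $S$ in $L$ and a quintic $R_\tau$. The pairs $(\tau,a)$ with $a\in R_\tau\cap L$ are parametrized birationally by $a\in L$.

A general line through $a$ in this plane is tangent to $S$ at $a$. Its normalized preimage in $X$ is a curve of genus one, with two points $P^\pm$ above $a$. The choices of $a$, the line and $P^+$ form a conic bundle over $L$, hence a geometrically rational surface. Over it we have a family of elliptic curves that dominates $X$, with the section $\zeta=P^+-P^-$. If $\zeta$ has infinite order, potential density follows from N\'eron's specialization theorem \cite[Chapter~9]{La}.

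\begin{lemma}
For at least one of the six lines, $\zeta$ has infinite order.
\end{lemma}

\begin{proof}
Suppose that $\zeta$ is torsion for $L$. Put $\tau=\rho^5$, replace $x_0$ by $x_0/\rho$, and let $\rho$ tend to $0$. Then $R_\tau$ tends to the smooth quintic
$$R:\ x_0^5+g_5(x_2,x_3)=0,$$
which meets $L$ transversally. Let $a\in R\cap L$ be the limit point. A general line through $a$ has a double cover branched at its other four points on $R$. The corresponding class $\zeta$ is torsion.

This family of elliptic curves, twisted so that $P^\pm$ are rational, has good reduction at the line $L$. In a suitable coordinate $z$ on $L$, the set $R\cap L$ consists of the fifth roots of unity, and $a=1$. The involution $z\mapsto1/z$ fixes $a$ and permutes the four branch points freely. So $\zeta$ has order two at $L$.

Specialization is injective on torsion here. Indeed, either the $j$-invariant is constant, or it has degree less than $p$ and there is no rational $p$-torsion. Hence $\zeta$ has order two for the general line.

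Translation by $\zeta$ therefore induces an involution of $R$ that preserves the lines through $a$. It is linear, because $R$ is a smooth plane quintic. It acts on $L$ by $z\mapsto1/z$, so it exchanges $o$ with $o'=L\cap\{x_0=0\}$. Consequently $R$ has a homology of order five with center $o'$, and its equation can be written as
$$(x_2+\alpha x_0+\alpha'x_3)^5+h(x_0,x_3)=0.$$
Comparing coefficients gives $\alpha=0$ and $g_5=(x_2+\alpha'x_3)^5+\alpha''x_3^5$. Thus an automorphism of $\PP^1$ of order five fixes the root of $f_6$ corresponding to $L$ and permutes the other five roots.

If this held for two of the lines, the stabilizer of the six roots in $\mathrm{PGL}_2$ would contain two different subgroups of order five. It is finite of order prime to $p$, so it would be icosahedral. But every orbit of the icosahedral group on $\PP^1$ has at least twelve points.
\end{proof}

This completes the proof of Theorem~A.

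\end{document}
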